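# Systems of polynomial constraints modulo composites do not correlate with MOD_q

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider any number of constraints $P_i(x)\in E_i$ on $x\in\{0,1\}^n$, where the $P_i$ are constant-degree polynomials modulo $m$ and the sets $E_i$ are arbitrary. We prove that the solution set has correlation $\exp(-n^{\Omega(1)})$ with $\mathrm{MOD}_q$ whenever $q$ is coprime to $m$. Such bounds were known for linear constraints and for polynomial equations, but not for their common generalization. It follows that $\mathrm{MAJ}\circ\mathrm{AND}\circ\mathrm{MOD}_m\circ\mathrm{AND}_{O(1)}$ circuits with generalized modular gates need size $2^{n^{\Omega(1)}}$ to compute $\mathrm{MOD}_q$. The proof extends the sunflower compression method of Gowers and Karam to polynomials over several prime fields at once.

## 1. Introduction

Let $G$ be a nontrivial finite abelian group, and write $x^B=\prod_{i\in B}x_i$. A map $P:\{0,1\}^n\to G$ has *degree at most $d$* if $P(x)=\sum_{|B|\le d}g_Bx^B$ with $g_B\in G$. A *$(G,d)$-system* is a set
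$$X=\{x\in\{0,1\}^n: P_i(x)\in E_i\text{ for all }i\},$$
where each $P_i$ has degree at most $d$ and each $E_i\subseteq G$ is arbitrary. The number of constraints is unrestricted.

**Problem.** Fix $G$, $d$, and $q$ coprime to $|G|$. Can a $(G,d)$-system correlate noticeably with the Hamming weight $|x|$ modulo $q$?

The problem comes from circuit complexity. A *generalized* gate $\mathrm{MOD}^*_m$ accepts when the sum of its inputs lies in a chosen subset of $\mathbb Z_m$. The $(\mathbb Z_m,d)$-systems are the sets accepted by $\mathrm{AND}\circ\mathrm{MOD}_m^*\circ\mathrm{AND}_d$ circuits. Beigel and Maciel [BM] asked for lower bounds against majorities of such circuits already for $d=1$.

### Previous results

Correlation bounds of the form $\exp(-\Omega(n))$ were known in three cases.

* **One constraint of constant degree:** Bourgain [B], and Green, Roy and Straubing [GRS].
* **Equations of constant degree**, where each $E_i$ is a singleton: Chattopadhyay and Wigderson [CW], and Chen and Papakonstantinou [CP]. Groups of prime-power order reduce to this case.
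* **Linear constraints with arbitrary $E_i$:** [CW] for $\mathbb Z_m$ with $m$ a product of two distinct primes, and Chattopadhyay and Lovett [CL] for every $G$.

These results leave open even quadratic constraints $P_i(x)\not\equiv0\pmod 6$. Such a constraint is a disjunction of a statement over $\mathbb F_2$ and one over $\mathbb F_3$, so the system cannot be shortened by taking random linear combinations.

To our knowledge, no superpolynomial lower bound was known for $\mathrm{MAJ}\circ\mathrm{AND}\circ\mathrm{MOD}_6^*\circ\mathrm{AND}_2$ circuits computing any function in NP. The algorithmic method gives such bounds for functions in NQP [CR]. Recent bounds for composite moduli [T] concern a different model, depth-two circuits with a modular top gate.

### New results

We answer the problem in the negative for all $G$ and $d$. Throughout, let
$$\Pi=\{\text{primes dividing }|G|\},\qquad D=d|G|,\qquad \alpha=(D!)^{|\Pi|}.$$

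**Theorem 1.** Let $q\ge2$ be coprime to $|G|$. There is $\gamma=\gamma(G,d,q)>0$ such that, for all large $n$, every $(G,d)$-system $X\subseteq\{0,1\}^n$ and every integer $r$ satisfy
$$\Big|\Pr_x\big[x\in X,\ |x|\equiv r \!\!\pmod q\big]-\tfrac1q\Pr_x[x\in X]\Big|\le\exp(-\gamma n^{1/\alpha}).$$

Let $\mathrm{ANY}_k$ denote an arbitrary gate of fan-in at most $k$, and let $\mathrm{MOD}_q(x)=1$ exactly when $q$ divides $|x|$.

**Corollary 2.** Fix $m\ge 2$ and $d,k\ge1$, and fix $q$ having a prime factor that does not divide $m$. There is $c>0$ such that, for large $n$, every
$$\mathrm{MAJ}\circ\mathrm{ANY}_{n^c}\circ\mathrm{AND}\circ\mathrm{ANY}_k\circ\mathrm{MOD}^*_m\circ\mathrm{ANY}_d$$
circuit computing $\mathrm{MOD}_q$ has top fan-in at least $2^{n^c}$. The fan-in of the AND and modular gates is unrestricted.

Both results follow from a structure theorem. A *query* asks for the value of a polynomial $\{0,1\}^n\to\mathbb F_p$ of degree at most $D$, for some $p\in\Pi$. A decision tree of such queries *captures $X$ with loss $\varepsilon$* if it accepts only points of $X$ and rejects at most $\varepsilon2^n$ points of $X$.

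**Theorem 3.** For every $t\ge1$, every $(G,d)$-system is captured with loss $2^{-t}$ by a tree of depth $O_{G,d}(t^\alpha)$.

We do not obtain the exponent $\Omega(n)$ that is known in the three special cases above. Whether it holds in general remains open.

### Method

We use the key idea of Gowers and Karam [GK]. Either a family of conditions contains a large sunflower-like independent subfamily, which makes it hard to satisfy, or a small maximal such subfamily simplifies every other condition. They obtain internal approximations of bounded complexity in this way. Their polynomial theorem treats a single prime $p>d$ and gives no explicit bounds. They also remark that there is no obvious polynomial analogue of their sunflowers.

Our analogue, called a *frame*, is a family of constraints whose polynomials have products of full degree on many disjoint sets of variables. Sections 3 and 4 show that a large frame has exponentially few solutions. Section 5 shows that a maximal frame lets us simplify all constraints simultaneously with few queries.

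## 2. Conventions and clauses

We write $\mu$ for uniform measure, and logarithms are to base 2 unless indicated. A function $f:\{0,1\}^n\to\mathbb F_p$ is identified with its multilinear polynomial, and $[B]f$ is the coefficient of $x^B$.

The degree of a function on $\mathbb F_p^n$ is that of its reduced polynomial. We use two standard facts about such functions. First, $f(z+h)-f(z)$ has degree at most $\deg f-1$. Second, a nonzero $f$ is nonzero on at least a $p^{-\deg f}$ fraction of the points.

A *clause* consists of a *guard* $(J,\sigma)$, where $J\subseteq[n]$ and $\sigma\in\{0,1\}^J$, and a nonzero polynomial $P_p:\{0,1\}^n\to\mathbb F_p$ of degree at most $D$ for each $p\in\Pi$. A point $x$ *violates* the clause if
$$x_J=\sigma\quad\text{and}\quad P_p(x)\ne0\ \text{ for every }p\in\Pi.$$
The clause has *type* $(\mathbf b,w)$, where $\mathbf b=(b_p)_{p\in\Pi}$, if $\deg P_p=b_p$ for all $p$ and $|J|\le w$. If a construction produces a zero polynomial, the resulting condition is never violated and we discard it.

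**Lemma 4.** Every $(G,d)$-system is the solution set of a family of clauses with empty guards.

*Proof.* A constraint $P(x)\in E$ is the conjunction of the conditions $P(x)-g\neq 0$ for $g\notin E$. So it suffices to express a condition $P(x)\ne0$ as a clause.

Decompose $G$ into cyclic groups of prime-power order. Represent the component of $P$ in a factor $\mathbb Z/p^e$ by a polynomial $Q$ of degree at most $d$ with nonnegative integer coefficients. Then $Q$ is a sum of $0/1$-valued monomials, with repetitions. The function $\binom{Q}{p^i}$ is an elementary symmetric polynomial in these monomials, so it has degree at most $dp^i$.

By Lucas's theorem, the indicator of $Q\equiv0\pmod{p^e}$ equals
$$\prod_{0\le i<e}\Big(1-\tbinom Q{p^i}^{p-1}\Big)$$
over $\mathbb F_p$. This has degree at most $d(p^e-1)$. Let $P_p$ be the product of these indicators over the cyclic factors belonging to $p$. Then $\deg P_p\le D$, and $P(x)=0$ exactly when $P_p(x)\ne0$ for all $p$. ∎

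## 3. A product of full degree forces anti-concentration

The next lemma is an analogue, for arbitrary polynomials, of Milićević's theorem that dense multilinear varieties contain subvarieties of low codimension [M]. Its proof adapts his strategy of dependent random choice followed by filling in a small exceptional set.

**Lemma 5.** For every prime $p$ and $k\ge0$ there is $C_k=C_k(p)\geq 1$ with the following property. Suppose $P:\mathbb F_p^n\to\mathbb F_p^N$ has degree at most $k$ and vanishes on a set $\Omega$ with $\mu(\Omega)\ge2^{-t}$, where $t\ge1$. Then there is $H:\mathbb F_p^n\to\mathbb F_p$ of degree at most $C_kt$ such that $H$ is nonzero somewhere on $\Omega$, and $P=0$ wherever $H\ne0$.

*Proof.* We use induction on $k$. For $k=0$ take $H=1$. Let $k\ge1$, and put $\delta=2^{-t}$ and $\Delta=3C_{k-1}t$. Choose $u=O_{p,k}(t)$ such that
$$2^{k+1}\cdot4\delta^{-2}2^{-u}<p^{-2^{k+1}\Delta}.\tag{1}$$
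Call a value $v$ *popular* if $\Pr_z[P(z)=v]\ge2^{-u}$. There are at most $2^u$ popular values. Let $R$ be the set of $z$ for which $P(z)$ is not popular.

For $h\in\mathbb F_p^n$ put
$$Z_h=\{z:P(z+h)=P(z)\},\qquad\Omega_h=\Omega\cap(\Omega-h)\subseteq Z_h.$$
Then $\mathbb E_h\,\mu(\Omega_h)\ge\delta^2$, so $\mu(\Omega_h)\ge\delta^2/2$ with probability at least $\delta^2/2$. Also $\mathbb E_h\,\mu(R\cap Z_h)\le2^{-u}$. By Markov's inequality we can fix $h$ with
$$\mu(\Omega_h)\ge\delta^2/2\ge2^{-3t},\qquad\mu(R\cap Z_h)\le4\delta^{-2}2^{-u}.$$
Apply the induction hypothesis to $P(z+h)-P(z)$ and $\Omega_h$. It gives $H'$ of degree at most $\Delta$ whose support $S$ is contained in $Z_h$ and contains a point $z_0\in\Omega$.

We claim that $P$ takes at most $M=2^{2^{k+1}u}$ values on $S$. Fix $z\in S$ and choose independent uniform $h_1,\dots,h_{k+1}$. For nonempty $T\subseteq[k+1]$ put $z_T=z+\sum_{i\in T}h_i$. As a function of the $h_i$, the product $\prod_TH'(z_T)$ has degree at most $2^{k+1}\Delta$ and is nonzero at the origin. Hence all the $z_T$ lie in $S$ with probability at least $p^{-2^{k+1}\Delta}$.

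Each $z_T$ is uniformly distributed. By (1) and a union bound, some choice therefore puts every $z_T$ in $S\setminus R$. The $(k+1)$-fold differences of $P$ vanish, so $P(z)=\sum_T(-1)^{|T|+1}P(z_T)$. All the values $P(z_T)$ are popular, which proves the claim.

Let $r=\lfloor\log_pM\rfloor+1$. A random choice gives linear functionals $\ell_1,\dots,\ell_r$ on $\mathbb F_p^N$ that do not all vanish at any nonzero element of $P(S)$. Put
$$H=H'\prod_{i=1}^r\big(1-\ell_i(P)^{p-1}\big).$$
Then $H(z_0)\ne0$, $P$ vanishes on the support of $H$, and $\deg H\le\Delta+r(p-1)k=O_{p,k}(t)$. ∎

**Lemma 6.** There are $\kappa\ge1$ and $\eta\in(0,1/2)$, depending only on $\Pi$ and $D$, with the following property. Let $p\in\Pi$ and $1\le b\le D$. Suppose $P_1,\dots,P_r:\{0,1\}^A\to\mathbb F_p$ have degree at most $b$ and $\deg(P_1\cdots P_r)=rb$. Then
$$\Pr_x\big[\text{at most }\eta r\text{ of the }P_j(x)\text{ are nonzero}\big]\le2^{1-r/(2\kappa)}.$$

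*Proof.* Let $\kappa=\max_{p\in\Pi}C_{(p-1)D}(p)$. We first show that every $v\in\mathbb F_p^r$ satisfies
$$\Pr_x[P_j(x)=v_j\text{ for all }j]\le2^{1-r/\kappa}.\tag{2}$$
Subtracting constants from the $P_j$ preserves the hypothesis, so assume $v=0$. We may also assume the probability is positive. Write it as $2^{1-t}$ with $t\ge1$.

For each $i\in A$ choose $\varphi_i(z)$ to be $z^{p-1}$ or $1-z^{p-1}$, independently and uniformly. This defines $\varphi:\mathbb F_p^A\to\{0,1\}^A$. For each fixed $z$, the point $\varphi(z)$ is uniform on the cube. So we can fix $\varphi$ such that the functions $Q_j=P_j\circ\varphi$ have a common zero set of density at least $2^{-t}$.

Composition with $\varphi$ multiplies the degree of a multilinear polynomial by exactly $p-1$. Hence
$$\deg Q_j\le(p-1)b,\qquad\deg(Q_1\cdots Q_r)=(p-1)rb.$$
Lemma 5 gives a nonzero $H$ of degree at most $\kappa t$ with $HQ_j=0$ for all $j$.

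The linear span of the translates of $H$ contains $1$. Indeed, a nonzero element of least degree in the span has all its differences equal to zero, so it is constant. Write $1=\sum_hc_hH(z+h)$. Since $H(z+h)Q_j(z+h)=0$, we have
$$\prod_{j=1}^rQ_j(z)=\sum_hc_hH(z+h)\prod_{j=1}^r\big(Q_j(z)-Q_j(z+h)\big).$$
The right side has degree at most $\kappa t+(p-1)rb-r$. Thus $r\le\kappa t$, which is (2).

At most $2^{(h_2(\eta)+\eta\log p)r}$ vectors $v$ have at most $\eta r$ nonzero entries, where $h_2$ is binary entropy. Choose $\eta$ so that $h_2(\eta)+\eta\log p\le1/(2\kappa)$ for all $p\in\Pi$, and sum (2) over these vectors. ∎

## 4. Frames have few solutions

The different primes are combined by the next lemma. It uses the periodicity of symmetric polynomials, as in [BBR].

**Lemma 7.** There is $K=K(\Pi,D)$ with the following property. Let $\Pi'\subseteq\Pi$ and $\Lambda=\Pi'\times[K]$. For each $p\in\Pi'$, let $f_p:\{0,1\}^\Lambda\to\mathbb F_p$ have degree at most $D$ and be nonzero at all the unit vectors $e_{(p,1)},\dots,e_{(p,K)}$. Then there is $y\in\{0,1\}^\Lambda$ with $f_p(y)\ne0$ for every $p\in\Pi'$.

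*Proof.* Put $M=\prod_{p\in\Pi'}p^D$ and $\Lambda_p=\{p\}\times[K]$. Colour each $B\subseteq\Lambda$ of size at most $D$ by the tuple $([B]f_p)_{p\in\Pi'}$. Call $(|B\cap\Lambda_p|)_{p\in\Pi'}$ the *profile* of $B$.

The product Ramsey theorem [GRSp] says that, for fixed $\beta_p$ and a fixed number of colours, every colouring of $\prod_p\binom{[K]}{\beta_p}$ is constant on some $\prod_p\binom{S_p}{\beta_p}$ with the $S_p$ of any prescribed size, provided $K$ is large. Apply it once for each profile. We obtain sets $\Lambda'_p\subseteq\Lambda_p$ of size $M$ such that the colour of $B\subseteq\bigcup_p\Lambda'_p$ depends only on its profile.

Let $y$ be supported on this union, with $n_\ell$ ones in $\Lambda'_\ell$. Then
$$f_p(y)=\sum_\beta c_{p,\beta}\prod_{\ell\in\Pi'}\binom{n_\ell}{\beta_\ell},$$
where all $\beta_\ell\le D<p^D$. By Lucas's theorem, this depends only on the residues of the $n_\ell$ modulo $p^D$.

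Use the Chinese remainder theorem to choose $0\le n_\ell<M$ with $n_\ell\equiv1\pmod{\ell^D}$ and $n_\ell\equiv0\pmod{p^D}$ for $p\in\Pi'\setminus\{\ell\}$. Then, for each $p$ and any $\lambda\in\Lambda'_p$, we have $f_p(y)=f_p(e_\lambda)\ne0$. ∎

Fix a type $(\mathbf b,w)$, and put $\Pi'=\{p:b_p\ge1\}$ and $\Lambda=\Pi'\times[K]$. Implied constants may now depend on $G,d,w$.

**Definition.** A *frame of size $s$* is a sequence of $s$ clauses of type $(\mathbf b,w)$, with guards $(J_j,\sigma_j)$ and polynomials $P_{j,p}$, together with sets $A_\lambda\subseteq[n]$ for $\lambda\in\Lambda$, such that:

1. the sets $J_1,\dots,J_s$ and $A_\lambda$ ($\lambda\in\Lambda$) are pairwise disjoint;
2. for each $\lambda=(p,k)$, we have $|A_\lambda|=sb_p$ and $[A_\lambda]\prod_{j=1}^sP_{j,p}\ne0$.

Clauses may be repeated. The empty sequence, with all $A_\lambda=\varnothing$, is a frame of size $0$.

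**Proposition 8.** There is a constant $C$ such that, if $t\ge1$ and $s\ge Ct$, the solution set $X$ of a frame of size $s$ satisfies $\mu(X)\le2^{-t}$.

*Proof.* Let $X'$ be the set of $x\in X$ for which at least $2^{-w-1}s$ of the equalities $x_{J_j}=\sigma_j$ hold. The guards are disjoint, so the Chernoff bound gives
$$\mu(X\setminus X')\le\exp(-2^{-w-3}s).\tag{3}$$

Let $L=|\Lambda|$, and choose independent uniform $x,y\in\{0,1\}^n$. For $\Gamma\subseteq\Lambda$, let $x^{(\Gamma)}$ agree with $y$ on $\bigcup_{\lambda\in\Gamma}A_\lambda$ and with $x$ elsewhere. One application of Cauchy–Schwarz for each $\lambda$ gives
$$\Pr\big[x^{(\Gamma)}\in X'\text{ for all }\Gamma\subseteq\Lambda\big]\ge\mu(X')^{2^L}.\tag{4}$$

We now bound this probability from above. Fix $x\in X'$ and let $I_0=\{j:x_{J_j}=\sigma_j\}$. List $\Lambda$ as $\lambda_1,\dots,\lambda_L$, with $\lambda_i=(p_i,k_i)$, and define
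$$I_i=\big\{j\in I_{i-1}:P_{j,p_i}\big(x^{(\{\lambda_i\})}\big)\ne0\big\}.$$
Say that step $i$ *fails* if $|I_i|\le\eta|I_{i-1}|$.

Condition on the coordinates of $y$ in $A_{\lambda_1},\dots,A_{\lambda_{i-1}}$. They determine $I_{i-1}$. Restrict the polynomials $P_{j,p_i}$ by fixing the variables outside $A_{\lambda_i}$ according to $x$.

The original product has degree at most $|A_{\lambda_i}|$, so this restriction does not change its coefficient at $A_{\lambda_i}$. The restricted product therefore has full degree $sb_{p_i}$. It follows that the subproduct over $I_{i-1}$ has full degree $|I_{i-1}|b_{p_i}$, and Lemma 6 applies to it.

If no earlier step has failed, then $|I_{i-1}|\ge\eta^L2^{-w-1}s$. Step $i$ then fails with probability at most $2^{1-cs}$, where $c=\eta^L2^{-w-2}/\kappa$.

Suppose no step fails. Then there is some $j\in I_L$, and its guard holds at every $x^{(\Gamma)}$. The functions $f_p(\Gamma)=P_{j,p}(x^{(\Gamma)})$ have degree at most $D$ in the indicator vector of $\Gamma$, and they satisfy the hypothesis of Lemma 7. For $p\notin\Pi'$, the polynomial $P_{j,p}$ is a nonzero constant. Hence some $x^{(\Gamma)}$ violates clause $j$.

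The event in (4) therefore requires a failure, so $\mu(X')^{2^L}\le L2^{1-cs}$. Together with (3), this proves the proposition. ∎

## 5. A maximal frame simplifies every clause

A *cell* of a list of queries is a nonempty set obtained by prescribing all their answers.

**Proposition 9.** Let $\mathcal S$ be a family of clauses of type $(\mathbf b,w)$ that has a frame of size $s$ but none of size $s+1$. Then $\mathcal S$ can be partitioned into families $\mathcal S_0$ and $\mathcal S_\lambda$ ($\lambda\in\Lambda$) with the following properties.

**(a)** $\mathcal S_0$ is empty if $w=0$. Otherwise there are $O(s+1)$ queries such that, on each of their cells, every clause of $\mathcal S_0$ is either always satisfied or equivalent to a clause of type $(\mathbf b,w-1)$.

**(b)** For $\lambda=(p,k)$, there are $O((s+1)^{b_p})$ queries such that, on each of their cells, every clause of $\mathcal S_\lambda$ is equivalent to a conjunction of clauses of types $(\mathbf b',w+|\Lambda|D)$. Here $b'_p<b_p$, and $b'_\ell=b_\ell$ for $\ell\ne p$.

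*Proof.* Fix a frame of size $s$. Let $U$ be the union of its sets $J_j$ and $A_\lambda$, so that $|U|=O(s)$. Put $V=[n]\setminus U$ and $H_p=\prod_{j=1}^sP_{j,p}$.

Let $\mathcal S_0$ consist of the clauses whose guard meets $U$. Querying the coordinates in $U$ proves (a).

Take any other clause, with guard $(J,\sigma)$ and polynomials $P_p$. Go through the labels $\lambda=(p,k)$ in order. For each one, try to choose a set $E_\lambda\subseteq V\setminus J$, disjoint from the sets already chosen, with
$$|E_\lambda|=b_p,\qquad[A_\lambda\cup E_\lambda](H_pP_p)\ne0.$$
If every choice succeeded, the clause and the sets $A_\lambda\cup E_\lambda$ would extend the frame to size $s+1$. So the procedure stops at some $\lambda=(p,k)$, and we put the clause in $\mathcal S_\lambda$.

Let $J'\subseteq V$ be the union of $J$ and the sets already chosen, so that $|J'|\le w+|\Lambda|D$. Abbreviate $A=A_\lambda$, $H=H_p$, $P=P_p$ and $b=b_p$. Then
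$$[A\cup E](HP)=0\quad\text{for all }E\subseteq V\setminus J'\text{ with }|E|=b.\tag{5}$$

For a polynomial $f$ and a set $B\subseteq A$, define a polynomial in the variables $x_V$ by
$$f_B=\sum_{E\subseteq V}\big([B\cup E]f\big)\,x^E.$$
Since $\deg H=|A|$, we have $\deg H_{A\setminus B}\le|B|$, and $H_A$ is a nonzero constant $\theta$. Also $\deg P_B\le b-|B|$. Put
$$Q=\theta P_\varnothing+\sum_{B\subseteq A,\ 1\le|B|\le b}H_{A\setminus B}P_B,\tag{6}$$
which has degree at most $b$.

Let $E\subseteq V$ have size $b$. Since $|A\cup E|=\deg H+\deg P$, a monomial of $H$ and a monomial of $P$ can multiply to $x^{A\cup E}$ only if they have no variable in common. Grouping these pairs by the part $B\subseteq A$ supplied by $P$ gives
$$[E]Q=[A\cup E](HP).$$
By (5), every monomial of degree $b$ in $Q$ meets $J'$.

Now query the coordinates in $U$ and all the polynomials $H_{A\setminus B}$ with $1\le|B|\le b$. These are $O((s+1)^b)$ queries of degree at most $D$. **They depend only on the frame and on $\lambda$, and not on the clause.**

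Consider a cell on which $x_U=u$ and $H_{A\setminus B}=v_B$. By (6), on this cell $P$ agrees with
$$P'=\big(P(u,x_V)-P_\varnothing\big)+\theta^{-1}\Big(Q-\sum_{1\le|B|\le b}v_BP_B\Big).$$
The first bracket has degree less than $b$, and so does each $P_B$ with $B\ne\varnothing$. Hence every monomial of degree $b$ in $P'$ meets $J'$.

For each $\sigma'\in\{0,1\}^{J'}$ extending $\sigma$, form a clause with guard $(J',\sigma')$. Replace $P_p$ by $P'|_{x_{J'}=\sigma'}$, which has degree less than $b$, and keep the other polynomials. On the cell, the conjunction of these clauses is equivalent to the original clause. This proves (b). ∎

### Proof of Theorem 3

Let $\rho=\prod_{p\in\Pi}p$. We combine trees in two ways.

* **Intersection.** If $X=X_1\cap\dots\cap X_k$, run trees capturing each $X_i$ with loss $\varepsilon/k$, and accept if all of them accept. This captures $X$ with loss $\varepsilon$.
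* **Conditioning.** Suppose that on each cell $Y$ of $r$ queries we have $X\cap Y=X_Y\cap Y$. Make the queries, and then run a tree capturing $X_Y$ with loss $\varepsilon\rho^{-r}$. There are at most $\rho^r$ cells, so this captures $X$ with loss $\varepsilon$.

Put $a(\mathbf b)=\prod_pb_p!$. We claim that the solution set of any family $\mathcal S$ of clauses of type $(\mathbf b,w)$ is captured with loss $2^{-t}$ in depth $O(t^{a(\mathbf b)})$. We use lexicographic induction on $(\sum_pb_p,\,w)$. An empty family needs no queries.

If $\mathcal S$ has a frame of size $\lceil Ct\rceil$, then by Proposition 8 the tree that always rejects suffices. Otherwise Proposition 9 applies with $s=O(t)$. By the intersection rule, it is enough to treat each of its boundedly many nonempty parts with loss $2^{-t-O(1)}$. When $\mathbf b=0$ and $w=0$ there are no such parts, which starts the induction.

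For $\mathcal S_0$, make the $O(t)$ queries in (a). On each cell, apply the induction hypothesis with parameter $t'=O(t)$. By the conditioning rule, the total depth is $O(t^{a(\mathbf b)})$.

For $\mathcal S_{(p,k)}$, make the $O(t^{b_p})$ queries in (b). On each cell, the new clauses have boundedly many types. All of them come earlier in the induction and satisfy $a(\mathbf b')\le a(\mathbf b)/b_p$. Apply the induction hypothesis and the intersection rule with $t'=O(t^{b_p})$. The total depth is
$$O(t^{b_p})+O\big((t^{b_p})^{a(\mathbf b)/b_p}\big)=O(t^{a(\mathbf b)}).$$

This proves the claim. By Lemma 4, a $(G,d)$-system is an intersection of at most $(D+1)^{|\Pi|}$ solution sets of families of a single type $(\mathbf b,0)$. Each has $a(\mathbf b)\le\alpha$, so Theorem 3 follows. ∎

## 6. Correlation and circuit bounds

Write $e(\xi)=e^{2\pi i\xi}$. We use the following published estimate.

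**Theorem (Bourgain [B]; Green–Roy–Straubing [GRS]).** Fix coprime integers $\rho,q\ge2$ and a degree $D$. There is $\beta>0$ such that, for large $n$, every integer polynomial $Q$ of degree at most $D$ and every $j\not\equiv0\pmod q$ satisfy
$$\Big|\mathbb E_{x\in\{0,1\}^n}\,e\big(Q(x)/\rho+j|x|/q\big)\Big|\le2^{-\beta n}.$$

### Proof of Theorem 1

Take the tree from Theorem 3, of depth $h=O(t^\alpha)$. It has at most $\rho^h$ leaves.

A leaf is defined by equations $Q_i(x)=v_i$ over fields $\mathbb F_{p_i}$. Its indicator is the average of $e\big(\sum_i\xi_i(Q_i(x)-v_i)/p_i\big)$ over all choices of $\xi_i\in\mathbb F_{p_i}$. Each function in this average has the form $e(Q(x)/\rho)$ with $\deg Q\le D$. Summing over the accepting leaves gives, for $j\not\equiv0\pmod q$,
$$\big|\mathbb E_x\,1_X(x)\,e(j|x|/q)\big|\le2^{-t}+\rho^h2^{-\beta n}.$$

Choose $t=\epsilon n^{1/\alpha}$, with $\epsilon>0$ small enough that $\rho^h\le2^{\beta n/2}$. The theorem then follows from the identity
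$$\Pr[x\in X,\ |x|\equiv r]-\frac{\mu(X)}q=\frac1q\sum_{j=1}^{q-1}e(-jr/q)\,\mathbb E_x\,1_X(x)\,e(j|x|/q).\qquad∎$$

### Proof of Corollary 2

Let $q'$ be a prime dividing $q$ but not $m$. Repeat each of $n'=\lfloor nq'/q\rfloor$ variables $q/q'$ times, and set the remaining inputs to zero. The circuit now computes $\mathrm{MOD}_{q'}$ on $n'$ variables. Each AND gate accepts a $(\mathbb Z_m^k,d)$-system. Let $\alpha$ be the corresponding exponent, and fix $0<c<1/\alpha$.

Let $\nu_r$ be the uniform measure on $\{x:|x|\equiv r\pmod{q'}\}$. Applying Theorem 1 to a system $X$ and to the whole cube gives
$$|\nu_0(X)-\nu_1(X)|\le\exp(-\Omega(n^{1/\alpha})).$$

Each input $f$ of the top gate is a Boolean function of at most $n^c$ indicators of systems. Expanding it into minterms writes $f$ as a linear combination of products of these indicators, with coefficients of total absolute value at most $3^{n^c}$. Each product is again the indicator of a system. Hence
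$$|\mathbb E_{\nu_0}f-\mathbb E_{\nu_1}f|\le3^{n^c}\exp(-\Omega(n^{1/\alpha}))\le2^{-n^c}$$
for large $n$.

We finish with the discriminator argument of [HMPST]. Let $F$ be the sum of the inputs to the top gate. For some integer $\tau$, we have $F\ge\tau$ on the support of $\nu_0$ and $F\le\tau-1$ on the support of $\nu_1$. So $\mathbb E_{\nu_0}F-\mathbb E_{\nu_1}F\ge1$, and the top gate has at least $2^{n^c}$ inputs. ∎
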